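# On hyperbolic three-manifolds without universally tight contact structures

Claude

*Autonomous unpublished manuscript*

The tight contact structures obtained by perturbing taut foliations have a property stronger than tightness: they remain tight on the universal cover. Such *universally tight* structures exist on every closed, oriented, irreducible three-manifold that has positive first Betti number [Ga, ET] or contains an incompressible torus [Co2, HKM1]. The question examined here is whether they exist on every closed hyperbolic three-manifold.

Let $\Sigma$ be the torus $\mathbf R^2/\mathbf Z^2$ with the origin replaced by its circle of directions. Put
$$B=\begin{pmatrix}2&1\\1&1\end{pmatrix},\qquad \tau(u,t)=(-Bu,\,t+1),\qquad X=(\Sigma\times\mathbf R)/\tau,$$
and orient $X$ by $-dx_1\wedge dx_2\wedge dt$. This is the sister of the figure-eight knot exterior.

Let $\tilde B:\mathbf R\to\mathbf R$ be the lift with fixed points of the action of $B$ on directions $\theta\in\mathbf R/2\pi\mathbf Z$. The torus $\partial X$ is the quotient of the plane by the transformations
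$$(\theta,t)\longmapsto(\tilde B^q\theta-p\pi,\ t+q),\qquad p\equiv q \pmod 2 .$$
A simple closed curve on $\partial X$ thus has a *type* $(p,q)$, primitive in this lattice and with $q\ge0$, and a *slope* $p/q$. The boundary of $\Sigma$ has type $(2,0)$, and two curves have intersection number $\frac12|pq'-p'q|$. We write $V(r)$ for the Dehn filling of $X$ of slope $r$. The main result is the following.

**Theorem 1.** *For every odd integer $q\ge5$, the closed manifold $V(1/q)$ is hyperbolic and carries no universally tight contact structure, for either orientation.*

These manifolds are pairwise distinct, since $H_1(V(1/q))=\mathbf Z/5\oplus\mathbf Z/q$. The first of them is the Weeks manifold, the closed orientable hyperbolic three-manifold of least volume [GMM]. The theorem has a dynamical consequence.

**Corollary 2.** *Every contact form on one of these manifolds has a contractible periodic Reeb orbit.*

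For a fixed orientation, the proof covers a whole interval of fillings.

**Theorem 3.** *Let $r$ be a rational number such that either $-1/3<r<0$, or $r=1/q$ with $q\ge5$ odd. Then $V(r)$ carries no positive, coorientable, universally tight contact structure.*

Hyperbolic manifolds without Reebless foliations were found by Roberts, Shareshian and Stein [RSS] and by Calegari and Dunfield [CD]. Such manifolds can still carry tight contact structures [Et], and the Weeks manifold does [St]. The closest earlier work is that of Min and Nonino [MN]. They classify the tight structures on a family of surgeries on the Whitehead link and show that most of these structures are virtually overtwisted. They also conjecture that a hyperbolic manifold lacks universally tight structures exactly when it is an L-space. To our knowledge, no closed hyperbolic manifold was known to lack them.

The strategy comes from Giroux's study of contact transformations [Gi3], which builds on Colin [Co1]. An isotopy of a convex surface is broken into finitely many elementary steps, and the tightness of a covering space restricts what the dividing set can do. We apply this to the isotopy that carries a fibre of $X$ once around the circle. Some statements of [Gi3] were corrected in [GM]; we use only the discretisation, in the form given by Honda [Ho2].

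Part A sets up the tools. Part B thickens the filling solid torus. Its method is that of Etnyre and Honda [EH], and similar thickening statements appear in [CM] and [MN]. The edge paths that occur there are those of Floyd and Hatcher [FH]. Part C finds an overtwisted disc in a cover in each remaining case. The first construction adapts the familiar overtwisted covers of thickened tori with mixed signs [Gi2, Ho1]. The second is an instance of Wand's overtwisted regions [Wa]; covers of open books were used for a similar purpose by Ito and Kawamuro [IK].

*Remark.* Nothing here decides whether every closed hyperbolic three-manifold carries a tight contact structure.

## A. Convex fibres and bypasses

Throughout, $r$ is a slope of type $(p,q)$ with $0<|r|<1/3$. Thus either $q\ge7$ or $(p,q)=(\pm1,5)$. We write $V=V(r)=X\cup N$, where $N$ is the filling solid torus.

**Lemma 4.** **a)** *The manifold $V$ is hyperbolic, and $V(-r)$ is $V$ with its orientation reversed.*

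**b)** *Let $g$ be a non-separating simple loop in $\Sigma$, based on $\partial\Sigma$. In $\pi_1V$, no power $g^k$ with $k\neq0$ lies in the image of $\pi_1N$.*

*Proof.* a) The manifold $X$ shares with the figure-eight knot exterior the double cover with monodromy $B^2$. The maximal cusp of the figure-eight knot is a rectangle with sides $2\sqrt3$ and $1$, and $-I$ acts on it by half the longitudinal translation. So a curve of type $(p,q)$ has length $\sqrt{3p^2+q^2}$. For $q\ge7$ this exceeds $6$, and $V$ is hyperbolic by the 6-theorem [Ag, La] and geometrisation. The fillings $(\pm1,5)$, of length $\sqrt{28}$ and with homology $(\mathbf Z/5)^2$, give the usual description of the Weeks manifold, $m003(-3,1)$ in the census.

The matrix $\left(\begin{smallmatrix}1&1\\1&0\end{smallmatrix}\right)$ commutes with $B$. It induces an orientation-reversing diffeomorphism of $X$ that changes $(p,q)$ into $(-p,q)$.

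b) Let $\lambda\in\pi_1V$ be the class of $\partial\Sigma$. Up to inversion, it is the $q$-th power of the core of $N$. If $\lambda$ were trivial, the core would be trivial too, because $\pi_1V$ is torsion-free. Then $\pi_1V$ would be a quotient of $\mathbf Z^2$. So $\lambda\ne1$.

After inverting $g$ or $\lambda$ if necessary, we have $\lambda=ghg^{-1}h^{-1}$ for some $h$. In particular $g\ne1$. Centralisers of non-trivial elements of $\pi_1V$ are cyclic and malnormal. If $g^k$ commuted with $\lambda$, the centraliser of $\lambda$ would contain $g$, then $hgh^{-1}$, then $h$. This would force $\lambda=1$. ∎

The cyclic cover $(\Sigma\times\mathbf R)/\tau^q$ of $X$ extends to an unbranched cover $V'\to V$, in which the meridian meets each fibre once. Hence $V'$ is an open book with page $\Sigma$. With the usual orientation of $\Sigma$, its monodromy $\Phi$ is $(-B)^q$, corrected in a collar by deforming the lifted boundary map
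$$\theta\longmapsto\tilde B^q\theta-p\pi \tag{1}$$
to the identity.

We now recall the facts we need about convex surfaces [Gi1, Ho1]; see also [CGH, §1] and [CM, §2.1]. Convex surfaces have Legendrian boundary, and we adjust their characteristic foliations without comment.

**(F1)** In a tight manifold, a convex surface other than a sphere has no contractible closed dividing curve. Let $C$ be a simple closed curve transverse to the dividing set $\Gamma$. If every component of the complement of $C$ meets $\Gamma$, then $C$ can be made Legendrian, with twisting $-\frac12|C\cap\Gamma|$. The rotation number of the boundary of a convex Seifert surface is $\chi(R_+)-\chi(R_-)$, where $R_\pm$ are the positive and negative regions.

**(F2)** A bypass is attached along an arc $\alpha$ that meets $\Gamma$ at its origin $x$, at one interior point $y$, and at its end $z$. Orient the surface so that its orientation, followed by the normal pointing to the bypass, is opposite to the ambient orientation. For a bypass *above* $\Sigma\times\{t\}$, this is the usual orientation of $\mathbf R^2$. Cutting $\Gamma$ at $x,y,z$ leaves a left and a right *branch* at each point. Pushing the surface across the bypass joins, along $\alpha$:

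- the right branches at $x$ and $y$;
- the left branches at $y$ and $z$;
- the left branch at $x$ and the right branch at $z$.

This rule is unchanged when $\alpha$ is reversed.

**(F3)** The existence of a bypass on a given side depends only on the isotopy class of $\alpha$ among attaching arcs. If there are bypasses on both sides along $\alpha$, the manifold is overtwisted.

**(F4)** Let a convex surface $S$ abut on another one along a component $C$ of $\partial S$ that meets the dividing set at least four times. If a dividing arc of $S$ cuts off a half-disc along $C$, there is a bypass along a subarc of $C$, with its middle point in that half-disc.

**(F5)** On a torus with essential dividing curves, a bypass can change their class only when there are exactly two of them. The new class is then *adjacent* to the old one, meaning that their intersection number is one. Suppose there are two curves and $\alpha$ lies on a closed geodesic $\gamma$. Turn the old direction counterclockwise until it is parallel to $\gamma$. The new class is the last adjacent class met on the way. In a tight manifold, the thickened torus swept out contains convex tori of all the intermediate rational slopes.

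From now on, $\xi$ is a positive, cooriented, universally tight contact structure on $V$. We arrange that $\partial N$ is convex, with two dividing curves of some type $(n,m)$, $m\ge1$, and is ruled by Legendrian curves parallel to $\partial\Sigma$. When $m\ge2$, we say that $N$ *thickens* if $X$ contains a bypass attached along a subarc of a ruling.

A *fibre* is a convex surface $F\subset\Sigma\times\mathbf R$ that is isotopic to $\Sigma\times\{0\}$, is bounded by a ruling, and is disjoint from $\tau F$. Its dividing set $\Gamma_F$ contains $m$ arcs. A *layer* is the region between two fibres $F<F'\le\tau F$. The interior of a layer embeds in $X$.

The dividing curves of $\partial N$ lift to parallel lines in the $(\theta,t)$-plane. Number the strips between them by $j\in\mathbf Z$, in the order of increasing $\theta$. Each strip contains one lifted endpoint of $\Gamma_F$, which we call the *end $j$* of $F$. When the corners of a layer are rounded,
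$$\text{the end } j \text{ of } F \text{ is joined to the end } j+1 \text{ of } F'. \tag{2}$$
To check the sign, use the model $\cos(m\theta)\,d\rho-\sin(m\theta)\,dt$ near $\partial X$, where $\rho$ increases into $X$. The outward normal of the rounded layer is $-\cos\sigma\,\partial_t-\sin\sigma\,\partial_\rho$, with $\sigma$ going from $0$ to $\pi$. The contact form takes the value $\sin(m\theta-\sigma)$ on it.

Call a fibre *regular* if none of its dividing arcs is boundary-parallel. Each arc is then isotopic to a straight segment. Its *class* is the corresponding primitive vector of $\mathbf Z^2$, up to sign. Disjoint arcs have equal or adjacent classes, and the signs of the regions alternate. So, apart from rectangles between parallel arcs, there are three possibilities:

- One class. The other regions are annuli, and the number of closed curves has the parity of $m$.
- Two classes, both of even multiplicity. The other region is an octagon.
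- Three classes, with multiplicities of equal parity. The other regions are two hexagons.

Straightening the arcs carries the end $j$ to a lifted direction $\theta_j(F)\in\mathbf R$. This sequence is non-decreasing, and $\theta_{j+m}=\theta_j+\pi$. Define the *position* of a direction $\theta$ by
$$\operatorname{pos}_F(\theta)=\tfrac12\bigl(\max\{j:\theta_j<\theta\}+\min\{j:\theta_j>\theta\}\bigr).$$
When some ends have direction $\theta$, this is their mean index. Clearly $\operatorname{pos}_F(\theta+\pi)=\operatorname{pos}_F(\theta)+m$.

The deck transformation $(-2,0)$ shifts the strips by $2m$, and $(n,m)$ preserves each of them. So the lift $(1,1)$ of $\tau$ shifts them by $n-m$. It follows that
$$\operatorname{pos}_{\tau F}(\tilde B\theta)=\operatorname{pos}_F(\theta)+n. \tag{3}$$

**Lemma 5.** **a)** *There is a sequence of fibres $(F_i)_{i\in\mathbf Z}$, on which $\tau$ acts by a positive shift of the index, such that $F_{i+1}$ is obtained from $F_i$ by a bypass above $F_i$.*

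**b)** *Let two regular fibres bound a layer. Suppose that a closed geodesic $\gamma$ meets the straightened dividing set of one of them at least four times, and more often than that of the other. Then the layer contains a bypass attached to the first fibre along a subarc of $\gamma$.*

*Proof.* a) This is discretisation. After an isotopy, the layer between $F_0$ and $\tau F_0$ is swept out by surfaces that are convex except at finitely many saddle connections, each of which amounts to a bypass ([Gi2], [Gi3, Lemma 15], [Ho2]). Extend the resulting sequence by $\tau$.

b) Realise $\gamma$ on both fibres by (F1), and join the two copies by a convex annulus. Some dividing arc of the annulus has both ends on the first copy. Apply (F4). ∎

We call a sequence as in a) a *chain*. The next lemma limits how positions can change across a layer.

**Lemma 6.** *Let $F<F'$ be regular fibres bounding a layer. Let $\theta$ be a direction of a class $v$ that is represented, on each fibre, by an arc disjoint from the dividing set. Put $d=\operatorname{pos}_{F'}(\theta)-\operatorname{pos}_F(\theta)$.*

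**a)** *The number $d$ is not $1$.*

**b)** *If $d=-1$ and $v$ has multiplicity at least two in $F'$, then $N$ thickens.*

*Proof.* Let $k,k'\ge0$ be the multiplicities of $v$ in $F$ and $F'$. They have the same parity when $d$ is an integer. For each $i\in\{-k/2,\,-k/2+1,\dots,k/2\}$, there is an arc $\beta\subset F\setminus\Gamma_F$ of class $v$ whose endpoints have the half-integer indices
$$\operatorname{pos}_F(\theta)+i\qquad\text{and}\qquad\operatorname{pos}_F(\theta)+m-i.$$
Take $i=0$ or $i=\frac12$, according to parity. Choose $\beta'\subset F'$ in the same way, with parameter $i'$.

The arcs $\beta$ and $\beta'$, together with two arcs in the vertical boundary, bound a non-separating disc in the layer. By (2), the two vertical arcs cross the dividing set
$$|d-1+(i'-i)|\qquad\text{and}\qquad|d-1-(i'-i)|$$
times.

a) If $d=1$, take $i'=i$. The boundary of the disc misses the dividing set, so (F1) makes it a Legendrian unknot with $tb=0$. This contradicts tightness.

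b) Here $i'-i$ can take each of the values $-1,0,1$. There are four crossings $c_1,\dots,c_4$, numbered going up the first vertical arc and down the second. They are shared between the two arcs as $3+1$, $2+2$ and $1+3$ respectively. The three curves are isotopic through curves transverse to the dividing set: one slides a crossing along a dividing arc of class $v$ in $F'$.

Make the disc convex. Its two dividing arcs cut off either $c_1$ and $c_3$, or $c_2$ and $c_4$. By (F4), there is a bypass along $c_1c_2c_3$ or along $c_2c_3c_4$. Each of these attaching arcs is isotopic to an arc in the vertical boundary that crosses three consecutive lines, hence to a subarc of a ruling. Now apply (F3). ∎

## B. Chains of fibres and thickening

The aim of this part is the following result.

**Proposition 7.** *The solid torus $N$ can be chosen so that $(n,m)=(1,1)$ and so that it contains a boundary-parallel convex torus of slope $(p+4)/q$.*

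The essential ingredient is the lemma below, whose proof we postpone.

**Lemma 8.** *If $-1/3<n/m\le1/3$, then $N$ thickens.*

*Proof of Proposition 7.* Start with a standard neighbourhood of a Legendrian core. After enough stabilisations, its slope is as close to $r$ as we wish. We may therefore assume that this slope lies in $(-1/3,1/3)$ and is smaller than $(p+4)/q$.

By (F5), thickening turns the dividing curves counterclockwise in the $(\theta,t)$-plane. It replaces the slope by the largest adjacent slope, and this decreases $m$. The slope $0$ is adjacent to $\pm1/3$, and edges of the Farey graph do not cross. So Lemma 8 can be applied repeatedly until the slope is $0$ or $1/3$. One more application gives the slope $1$. Since $(p+4)/q\le1$, the last assertion follows from (F5). ∎

To prove Lemma 8, we list the steps that a chain can take. In what follows, $a$ and $b$ are vectors with $\det(a,b)=1$, and $c=a+b$. Their directions are lifted to an interval of length less than $\pi$. A monomial such as $a^kcb^l$ records the classes of the arcs and their multiplicities. The symbol $a^m\circ$ means $m$ arcs of class $a$ and exactly one closed curve. When $x$ and $z$ lie on the same dividing arc, we say that $\alpha$ *drifts right* if $z$ lies on the right branch at $x$, and *drifts left* otherwise.

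**Lemma 9.** *Suppose that $m\ge2$ and that $N$ does not thicken. Then every fibre is regular. A bypass above a fibre either leaves all the $\theta_j$ unchanged or is one of the following moves.*

| Move | Effect | $\alpha$ meets | Positions |
|---|---|---|---|
| opening | $a^m\circ\to a^{m-2}cb$ | $a,\circ,a$ | that of $a$ is fixed |
| transfer, $k\ge3$ | $a^kcb^l\to a^{k-2}cb^{l+2}$ | $a,c,a$ | those of $a$ and $b$ are fixed |
| closing | $acb^{m-2}\to b^m\circ$ | $a,c,a$, drifting left | that of $b$ is fixed |
| flip | $acb^{m-2}\to c\,(c+b)\,b^{m-2}$ | $a,c,a$ or $c,a,c$, drifting right | that of $b$ is fixed, that of $c$ drops by $1$ |
| twist | $a^2b^{m-2}\to c^2b^{m-2}$ | $a,a,a$ | $c$ takes the position of $a$ |

*The twist requires $m$ even, and the other moves require $m$ odd. In an opening, a lift of $\alpha$ joins a block of arcs to its translate by $b$. If there is at most one closed curve and $\alpha$ lies on a closed geodesic, the bypass is one of these five moves.*

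*Proof.* Regularity follows from (F4). Write $\alpha_1=xy$ and $\alpha_2=yz$ for the halves of $\alpha$.

Suppose first that one half cobounds a disc in its region with a subarc of $\Gamma_F$. By (F2), the bypass then creates a contractible curve, which is excluded, or changes nothing, or adds two parallel closed curves. This case does not arise on a geodesic. Assume from now on that neither half is of this kind.

Call $\alpha_1$ *bad* if it bounds a quadrilateral together with the right branches at $x,y$ and a segment of $\partial F$. Define a bad $\alpha_2$ in the same way, with the left branches at $y,z$. A half that crosses a rectangle is always bad. By (F2), a bad half produces a boundary-parallel arc unless its branches are cut elsewhere. Hence:

$(*)$ *If a half is bad, the remaining point of $\alpha\cap\Gamma_F$ lies on one of the two branches concerned.*

We compute in the plane, in linear coordinates where $a=(1,0)$ and $b=(0,1)$.

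*Suppose $y$ lies on a closed curve.* Both halves cross annuli. If $x$ or $z$ also lies on a closed curve, two closed curves disappear and the arcs are unchanged. Otherwise the dividing set is $a^m\circ$, and we may assume that $\alpha$ runs from the bottom of the unit square to its top. Rule (F2) replaces the two outer arcs and the closed curve by arcs from $(1,0)$ to $(1,1)$ and from $(0,0)$ to $(1,1)$. This is an opening.

*Suppose $y$ lies on an arc $e$ whose class has multiplicity at least two.* After reversing $\alpha$ if necessary, $\alpha_2$ crosses a rectangle from $e$ to a parallel arc $e'$. By $(*)$, $x$ lies on the left branch at $y$ or on the left branch at $z$.

In the first case, $\alpha_1$ joins $e$ to itself in an annulus and cuts off a segment of $\partial F$ on its right. It is therefore bad. Since $z\notin e$, this contradicts $(*)$.

In the second case, the outer sides of $e$ and $e'$ border the same region. So the multiplicity is two, and that region is the octagon or the only annulus. We may assume that $\alpha_1$ crosses the unit square upwards. By (F2), both new arcs have class $(1,1)$. This is a twist.

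*Suppose $y$ lies on an arc whose class has multiplicity one.* Then there are three classes. Name them so that this arc is the diagonal $c$ of the unit square. Each half crosses one of the two triangles, and it is bad exactly when its other endpoint lies on a vertical side.

If neither half is bad, $\alpha$ runs from the bottom to the top. There are three subcases.

- The class $a$ has multiplicity at least three. Its two outer arcs and the diagonal are replaced by the two vertical sides and a diagonal. This is a transfer.
- The class $a$ has multiplicity one and $\alpha$ drifts left. We get the two vertical sides and a closed curve of class $b$. This is a closing.
- The class $a$ has multiplicity one and $\alpha$ drifts right. We get arcs from $(0,0)$ to $(1,1)$ and from $(0,-1)$ to $(1,1)$. This is a flip.

If a half is bad, $(*)$ shows that $b$ has multiplicity one and that $\alpha$ meets $b,c,b$, drifting right. The new arcs run from $(0,0)$ to $(0,1)$ and from $(0,1)$ to $(1,0)$. After renaming $(c,b,-a)$ as $(a,c,b)$, this is the second kind of flip.

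The assertions on positions follow because the untouched arcs keep their ends. ∎

*Proof of Lemma 8.* Suppose that $N$ does not thicken, and take a chain. In the given range of slopes, the only types with $m\le6$ are $(0,2)$, $(1,3)$ and $(\pm1,5)$.

Let $e_1,e_2$ be the standard basis. Call a class *positive* or *negative* according to the sign of the product of its coordinates. Iterating $B$ shows that all classes are positive far up the chain and negative far down it. A positive class is never adjacent to a negative one.

**Case 1: $m$ is even and $m\ge8$.** Some class has multiplicity at least four. No twist changes the set of such classes. So this finite non-empty set is invariant under $B$, which is impossible.

**Case 2: $m=2$.** The chain must contain a twist $F\to F'$. If the ends $j,j+1$ of $F$ have the direction of $a$, then $c$ has position $j+\frac32$ in $F$ and $j+\frac12$ in $F'$. By Lemma 6b, $N$ thickens.

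**Case 3: $m$ is odd and $m\ge5$.** Call a class *dominant* if its multiplicity is at least $m-2$. Only a transfer can change the dominant class or its position. Ignoring the steps that leave the arcs unchanged, transfers come in runs that lead from $a^{m-2}cb$ to $acb^{m-2}$. Throughout a run, the position of $b$ exceeds that of $a$ by $(m+1)/2$.

The successive dominant classes give vectors $w_i$ with $\det(w_i,w_{i+1})=1$ and $w_{i+k}=\pm Bw_i$, for some $k\ge1$. The sequence passes from negative to positive classes, so we may assume that $w_0$ is $e_1$ or $e_2$. In both cases $|\det(w_0,Bw_0)|=1$.

We claim that $k=1$. Suppose $k\ge2$, so that any two consecutive runs lie in one layer. Let them lead from $a$ to $b$ and from $b$ to $w=sb-a$, with $s\in\mathbf Z$. At the end of the second run, a geodesic of class $w$ meets the dividing set twice. For $|s|\le1$, compare this with the first run.

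- If $s=-1$, the geodesic meets $a^{m-2}cb$ in $m-1$ points and misses $c$. Every move from this dividing set has an attaching arc that meets $c$.
- If $s=0$, the geodesic meets $acb^{m-2}$ in $m-1$ points and misses $a$. Every move from this dividing set has an attaching arc that meets $a$.
- If $s=1$, the geodesic meets $acb^{m-2}$ in the cyclic order $a,c,b,\dots,b,c$. The moves from this dividing set meet $a,c,a$, or $c,a,c$, or $b,a,b$. Only $c,a,c$ occurs on the geodesic, and there it drifts left.

In each case, Lemma 5b gives a bypass that Lemma 9 forbids. Thus $w_{i+1}=s_iw_i-w_{i-1}$ with $|s_i|\ge2$ for all $i$. By induction, $|\det(w_0,w_i)|$ is strictly increasing for $i\ge0$. So $|\det(w_0,w_k)|\ge2$, a contradiction.

Hence $k=1$. If $w_0=e_1$, with direction $0$, the next dominant direction is $\tilde B(0)$, and (3) gives $n=(m+1)/2$. If $w_0=e_2$, with direction $\pi/2$, the next one is $\tilde B(\pi/2)+\pi$, and (3) gives $n=(m+1)/2-m$. So $n/m>1/2$ or $n/m\le-2/5$, contrary to the hypothesis.

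**Case 4: $(n,m)=(1,3)$.** Consider the first fibre of the chain that has a positive class. It arises either from an opening of $e_1^3\circ$ or $e_2^3\circ$, or from a flip that produces
$$T_0=\{(1,0),(0,1),(1,1)\}.$$
Put also $T_1=\{(1,0),(1,1),(2,1)\}$. We show in turn that no fibre $F$ has dividing set $e_1^3\circ$, $T_1$, $T_0$ or $e_2^3\circ$. Each time we apply Lemma 5b between $F$ and $\tau F$, and call the new fibre $F^+$. Let $\omega=\tilde B(0)$, the direction of $(2,1)$. By (3),
$$\operatorname{pos}_{\tau F}(\omega)=\operatorname{pos}_F(0)+1.$$

*The set $e_1^3\circ$.* The geodesic $(2,1)$ meets $\Gamma_F$ four times and misses $\Gamma_{\tau F}$. The bypass is an opening with $a=(1,0)$ and $b=(2,1)$. So $\operatorname{pos}_{F^+}(\omega)=\operatorname{pos}_F(0)+2$. By Lemma 6b applied to $F^+<\tau F$, the solid torus thickens.

For the next two sets, we use the following observation. Suppose the classes are $e$, $f$ and $g=f-e$, with $\det(e,f)=1$. Let $\gamma$ be a geodesic of class $2e+f$ or $e+2f$. It meets the dividing set six times, and every second crossing lies on $g$. By Lemma 9, a bypass along $\gamma$ has both ends on the same arc. If it meets $e$ and $g$, it drifts right, because $\gamma$ points clockwise of $f$. It is then the flip to $\{e,f,e+f\}$. If it meets $f$ and $g$, it drifts left, and it is the closing to $e^3\circ$.

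*The set $T_1$.* Take $e=(2,1)$, $f=(1,1)$ and $\gamma=(5,3)$. This geodesic meets $\Gamma_{\tau F}$ twice. After a closing, $\tau^{-1}F^+$ has dividing set $e_1^3\circ$, which is excluded. After a flip, the position of $\omega$ drops from $\operatorname{pos}_F(0)+1$ to $\operatorname{pos}_F(0)$. This contradicts Lemma 6a for $F^+<\tau F$.

*The set $T_0$.* Take $e=(1,0)$, $f=(1,1)$ and $\gamma=(3,2)$. This geodesic meets $\Gamma_{\tau F}$ twice. The result is $T_1$ or $e_1^3\circ$, and both are excluded.

*The set $e_2^3\circ$.* The geodesic $(1,1)$ meets $\Gamma_F$ four times and misses $\Gamma_{\tau F}$. The bypass is an opening with $a=(0,1)$ and $b=(-1,-1)$. It produces $T_0$, which is excluded. ∎

## C. Proof of the theorems

We use two results on open books.

**Theorem 10** (Etnyre and Van Horn-Morris [EV]). *Let $\xi$ be a tight contact structure on a closed atoroidal three-manifold. If the binding of an open book with page $S$ is isotopic to a positive transverse link with self-linking number $-\chi(S)$, then the open book supports $\xi$ up to isotopy.*

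**Theorem 11** (Honda, Kazez and Matić [HKM2]). *If the monodromy of an open book sends some properly embedded arc strictly to the left at one of its endpoints, the supported contact structure is overtwisted.*

Choose $N$ as in Proposition 7, so that every fibre has exactly one dividing arc.

**Lemma 12.** *Some fibre has a boundary-parallel dividing arc.*

*Proof.* Suppose that all fibres are regular. Cap each of them with a disc containing one dividing arc. This gives a torus with essential dividing curves, to which the combinatorial part of (F5) applies.

*Step 1: a fibre with dividing set $e_1\circ$.* Along a chain, the class changes by adjacent steps and passes from negative to positive. At some moment it therefore leaves $e_1$ or $e_2$, and at that moment there is exactly one closed curve. If the dividing set is $e_2\circ$, the geodesic $(2,1)$ meets $\Gamma_F$ four times and $\Gamma_{\tau F}$ twice. Lemma 5b and (F5) then give a fibre with dividing set $e_1\circ$. Fix such a fibre $F$, and let $j$ be its end of direction $0$.

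*Step 2: two bypasses.* Apply Lemma 5b above $F$ with $\gamma=(3,2)$, and below $F$ with $\gamma=(1,-2)$. In both cases the intersection numbers are four and two. We obtain attaching arcs $\alpha^\pm$ and fibres
$$\tau^{-1}F<F^-<F<F^+<\tau F.$$
By (F5), the class of $F^+$ is $(2,1)=Be_1$ and the class of $F^-$ is $(1,-1)=B^{-1}e_1$.

We claim that both $\alpha^+$ and $\alpha^-$ have their middle point on the closed curve. Suppose that $\alpha^+$ has its middle point on the arc. In the plane, the arcs lie at integer heights and the closed curve at half-integer heights. By (F2), the new arc starting at the end $j$ leaves the origin, climbs along a lift of $\alpha^+$ to height $\frac12$, runs left to the next lift of $\alpha^+$, and climbs to a lattice point at height $1$. So $0<\theta_j(F^+)<\pi$, that is, $\theta_j(F^+)=\tilde B(0)$. By (3), this direction has position $j+1$ in $\tau F$. This contradicts Lemma 6a.

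For $\alpha^-$, the mirror computation would give $\theta_j(F^-)=\tilde B^{-1}(0)$. This direction has position $j-1$ in $\tau^{-1}F$, which contradicts Lemma 6a again. The claim follows.

The regions of $F$ are two annuli $R_\pm$, and each contains one segment $\sigma_\pm$ of $\partial F$. Both attaching arcs cross both annuli and have their endpoints on the dividing arc. We shall extend a lift of $F$ so that lifts of these two arcs become isotopic.

*Step 3: an extension into the solid torus.* Let $N_2\to N$ be the cover of degree $2q$. Its boundary lattice is generated by the meridian $(p,q)$ and the longitude $(4,0)$. Let $L\subset\partial N_2$ be a curve covering $\partial F$. It is a longitude of class $(4,0)$ and has twisting $-2$.

On the convex torus given by Proposition 7, realise a Legendrian curve parallel to the dividing curves. It is covered by a curve $L'\subset N_2$ of class $(p+4,q)$. Thus $L'$ is isotopic to the core, and its contact framing differs by one meridian from the framing given by $L$. After stabilising $L'$ if necessary, its twisting relative to an annulus from $L$ to $L'$ is $-1$.

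Make this annulus convex, extending the lift of $F$ smoothly along $L$. Its dividing set has four endpoints on $L$ and two on $L'$. So one of its arcs cuts off a half-disc along $L$. The base of this half-disc covers $\sigma_+$ or $\sigma_-$; we may assume it is $\sigma_+$.

Now pass to the universal cover $\tilde V$. Let $\tilde F$ be a component of the preimage of the page $F\subset V'$. The annulus lifts to a convex strip in a component of the preimage of $N$. By a deck transformation, we can attach such a strip to $\tilde F$ so that a half-disc caps any prescribed lift of $\sigma_+$.

*Step 4: an overtwisted disc.* Let $g$ be the class of the core of $R_+$. It has infinite order by Lemma 4b. So the closed dividing curve lifts to a line in $\tilde F$, bordered by two strips $\tilde R_\pm$. The other side of $\tilde R_\pm$ consists alternately of lifts of the dividing arc and lifts of $\sigma_\pm$. The powers of $g$ permute each of these families transitively.

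Choose lifts of $\alpha^+$ and $\alpha^-$ that cross this line and end on the same dividing arc of $\partial\tilde R_-$. Their other endpoints are separated, along $\partial\tilde R_+$, by finitely many lifts of $\sigma_+$. By Lemma 4b, these segments lie on distinct components of the preimage of $N$. We can therefore cap all of them at once, using disjoint strips from Step 3.

On the resulting embedded convex surface, the two lifted attaching arcs are isotopic. One carries a bypass above the surface, and the other a bypass below it. These bypasses lie in different layers of $V'$ and have their interiors outside the preimage of $N$. By (F3), $\tilde V$ is overtwisted. This is a contradiction. ∎

**Lemma 13.** *Up to isotopy and coorientation, the lift of $\xi$ to $V'$ is supported by the open book $(\Sigma,\Phi)$.*

*Proof.* Take a fibre $F$ as in Lemma 12. In $V'$, its boundary is isotopic to the binding. Its regions are a half-disc, one region of Euler characteristic $-1$, and possibly some annuli.

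If no closed dividing curve is parallel to $\partial F$, the first two regions are adjacent and have opposite signs. Then $\partial F$ has $tb=-1$ and rotation number $\pm2$. Otherwise, the region next to the half-disc is an annulus. By (F1), its core can be made Legendrian, with $tb=0$ and rotation number $\pm1$.

In both cases, a transverse push-off has self-linking number $1=-\chi(\Sigma)$. After reversing the coorientation if necessary, it is oriented as the binding. Since $V'$ is hyperbolic, Theorem 10 applies. ∎

### Proof of Theorem 3: the case $r<0$

We have $|\tilde B^q\theta-\theta|<\pi$ and $p\le-1$. So the map (1) strictly increases every direction, and $\Phi$ sends every straight arc strictly to the left. By Lemma 13 and Theorem 11, the lift of $\xi$ to $V'$ is overtwisted. This is a contradiction. ∎

### Proof of Theorem 3: the case $r=1/q$

This time we need a further cover. Put $C=B^q$ and $\Lambda=(I+C)\mathbf Z^2$. Let $P\to\Sigma$ be the cover obtained from $\mathbf R^2/\Lambda$ by blowing up the points of $\mathbf Z^2/\Lambda$. The map $-C$ fixes all these points. So $\Phi$ lifts to a diffeomorphism of $P$ that is the identity on the boundary, still denoted $\Phi$.

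The open book $(P,\Phi)$ is a finite unbranched cover of $V'$. By Lemma 13, it supports the lift of $\xi$. We show that it is overtwisted.

Put $w=e_2-e_1$, and consider the two segments
$$\beta=[0,w],\qquad\beta'=e_2-\beta=[e_2,e_1].$$

**Claim.** *Their four endpoints are distinct modulo $\Lambda$. The arc $\Phi(\beta)$ meets $\beta$ only at its endpoints, and it crosses $\beta'$ at exactly one point $y$.*

To prove this, let $\varphi$ be the golden ratio, and put
$$\kappa=\varphi^{2q},\qquad\ell_+(i,j)=\varphi i+j,\qquad\ell_-(i,j)=\varphi j-i.$$
Then $\ell_\pm\circ C=\kappa^{\pm1}\ell_\pm$ and $\ell_+\ell_-=\varphi\,(j^2+ij-i^2)$. So $|\ell_+\ell_-|\ge\varphi$ on $\mathbf Z^2\setminus\{0\}$, and $|\ell_+\ell_-|>\kappa\varphi$ on $\Lambda\setminus\{0\}$. The differences of the four endpoints satisfy $|\ell_+\ell_-|\le5\varphi$. This proves the first assertion.

An intersection of $-C\beta$ with $\beta\cup\beta'$ is a solution of
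$$u'+Cu=(I+C)o,\qquad u\in\beta,\quad u'\in\beta\cup\beta',\quad o\in\mathbf Z^2 .$$
For such a solution,
$$\ell_+(o)=\frac{\ell_+(u')+\kappa\,\ell_+(u)}{1+\kappa},\qquad \ell_-(o)=\frac{\kappa\,\ell_-(u')+\ell_-(u)}{1+\kappa}.$$
The pair $(\ell_+,\ell_-)$ takes its values in $[-\varphi^{-1},0]\times[0,\varphi^2]$ on $\beta$, and in $[1,\varphi]\times[-1,\varphi]$ on $\beta'$. Hence
$$-\varphi^{-1}\le\ell_+(o)\le\frac{\varphi}{1+\kappa}<\varphi^{-1},\qquad-1\le\ell_-(o)\le\varphi^2 .$$
In this rectangle, $|\ell_+\ell_-|<\varphi$ except at the corner $w$. So $o=w$ or $o=0$.

If $o=w$, then $u=u'=w$. If $o=0$, then $u'$ lies on the segment from $0$ to $-Cw=B^{q-1}e_1$, a vector with positive integer coordinates. This segment meets $\beta$ only at $0$ and crosses $\beta'$ once.

Finally, by (1), the arc $\Phi(\beta)$ turns clockwise by less than $\pi$ in each of the two collars. So it leaves $\beta$ to the right at both ends, and the collars contain no further intersections. The claim is proved.

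The involution $u\mapsto e_2-u$ commutes with $\Phi$. Therefore $\Phi(\beta')$ meets $\beta'$ only at its endpoints, leaves it to the right, and crosses $\beta$ only at $x=e_2-y$. The points $0,y,e_2,x$ are the vertices of an embedded parallelogram $Q$, which has no puncture in its interior.

Let $K$ be the simple closed curve $\beta\cup\Phi(\beta)$, pushed into the interior of $P$. Since $\Phi(\beta)$ leaves $\beta$ to the right at both ends, $K$ crosses $\beta$ once, and the right-handed Dehn twist $D_K$ sends $\beta$ to $\Phi(\beta)$. So we may assume that
$$\Psi=D_K^{-1}\circ\Phi$$
fixes $\beta$. Then $(P,\Phi)$ is a positive stabilisation of $(P_0,\Psi)$, where $P_0$ is $P$ cut along $\beta$. The two open books support the same contact manifold.

We now follow the arc $\Psi(\beta')$. The arc $\Phi(\beta')$ crosses $K$ only at $x$, and $K$ crosses $\beta'$ only at $y$. So $\Psi(\beta')$ runs from $e_2$ to $x$, turns left towards $0$, and follows $\Phi(\beta)$ through $y$. It then completes the circuit of $K$ and continues along $\Phi(\beta')$.

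The only interior intersection of this arc with $\beta'$ is $y$, and $Q$ is a bigon between the two arcs. Push $\Psi(\beta')$ across $Q$. Its interior is now disjoint from $\beta'$, and it leaves $e_2$ on the *left* of $\beta'$.

The two arcs are not isotopic relative to their endpoints. Indeed, $\beta'$ joins different boundary components of $P_0$. If $\Psi$ fixed it, the open book would contain a non-separating sphere, which is impossible in a hyperbolic manifold.

Thus $\Psi$ sends $\beta'$ strictly to the left. By Theorem 11, the lift of $\xi$ is overtwisted. This is a contradiction. ∎

### Proof of Theorem 1

The manifold $V(1/q)$ is hyperbolic by Lemma 4a. Its first homology has odd order, so every plane field on it is coorientable. Theorem 3 with $r=1/q$ excludes positive universally tight structures. By Lemma 4a, a negative one would give a positive one on $V(-1/q)$, and Theorem 3 excludes that too. ∎

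### Proof of Corollary 2

By Theorem 1, the universal cover contains an overtwisted disc. The fundamental group is residually finite, so this disc embeds in a finite cover. By Hofer's theorem [Hof], every contact form defining an overtwisted structure on a closed three-manifold has a contractible periodic Reeb orbit. The projection of that orbit is the required one. ∎
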